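# Deformed Hermitian Yang–Mills metrics and Bridgeland stability in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a line bundle on a polarised complex projective manifold of any dimension. We prove that if $L$ carries a deformed Hermitian Yang–Mills metric, of any phase, then for all large $k$ the power $L^k$ is Bridgeland stable for Chunyi Li's stability condition at $k$ times the Kähler class. In the supercritical range we prove a converse. The main tool is a holomorphic Morse inequality for Harder–Narasimhan filtrations. As an application, special Lagrangian sections in mirrors of toric weak Fano manifolds are stable at large scale, for a stability condition whose central charge is exactly the period.

## 1. Introduction

### 1.1 The problem and previous results

The Thomas–Yau–Joyce conjecture [TY, Jo] predicts that special Lagrangians correspond to Bridgeland stable objects. Its mirror, formulated by Collins and Yau [CY], predicts that a line bundle has a deformed Hermitian Yang–Mills (dHYM) metric exactly when it is Bridgeland stable.

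At a fixed Kähler class this is false, already on $\mathrm{Bl}_p\mathbb P^2$ (Collins–Shi [CS]). The dHYM equation is invariant under $(L,\omega)\mapsto(L^k,k\omega)$, while stability is not. Stoppa [St1] therefore compared the two for $k\gg0$. The best previous results are these.

- **Surfaces.** For generic classes on toric surfaces, Stoppa [St1] proved that stability implies solvability, and proved the converse assuming the Arcara–Miles conjecture. Fan [Fa] extended this to all surfaces. Mäkelä [Mä] proved the required form of that conjecture, which settles the surface case.
- **Threefolds.** Stoppa [St2] proved that semistability implies solvability for a class of line bundles and polarisations on certain toric threefolds.
- **Any dimension.** Supercritical solvability is equivalent to a numerical condition on subvarieties (Chen [Ch], Chu–Lee–Takahashi [CLT]). Stoppa [St1] turned this into phase inequalities for particular triangles. Li [Li] constructed stability conditions on every projective manifold. Xu [Xu] compared them with Gieseker stability for a fixed numerical class.

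To my knowledge, neither implication was known for general manifolds of dimension at least three.

### 1.2 Results

Let $X$ be a connected complex projective manifold of dimension $n\ge1$, with a very ample divisor $H$ and a Kähler form $\omega\in c_1(H)$. Let $z=b+ia$ lie in the upper half-plane $\mathbb H$. We regard $a\omega$ as the Kähler form and $b\omega$ as the $B$-field.

Let $L$ be a line bundle and $\alpha\in c_1(L)$ a smooth closed real $(1,1)$-form, with eigenvalues $\lambda_j$ relative to $\omega$. Its *Lagrangian angle* is
$$\vartheta=-\sum_j\arg(\lambda_j-z)=\sum_j\operatorname{arccot}\frac{\lambda_j-b}{a}\in(0,n\pi).$$
The dHYM equation at $z$ says that $\vartheta$ equals a constant $\theta$. We call $\theta$ *supercritical* if $\theta\in(0,\pi)\cup((n-1)\pi,n\pi)$.

Fix an embedding $f:X\to\mathbb P^M$ with $f^*\mathcal O(1)=\mathcal O(H)$. For $\operatorname{Im}z\gg0$, Li's stability condition $\sigma_z$ on $D^b(X)$ has central charge
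$$Z_z(F)=\int_Xe^{-zH}\operatorname{ch}(F)\,\gamma_f,\qquad \gamma_f=\operatorname{td}(X)/f^*\operatorname{td}(\mathbb P^M).$$
We shift the usual convention so that points have charge $1$ and phase $0$.

Suppose $F$ has Harder–Narasimhan (HN) factors $F_j$ of phases $\phi_j$ for a stability condition $\sigma$. Write $\phi^\pm_\sigma(F)$ for the extreme phases, and set
$$m_{\sigma,t}(F)=\sum_j|Z(F_j)|e^{\pi t\phi_j},\qquad m_\sigma=m_{\sigma,0},\qquad d(\sigma,\tau)=\sup_{F\ne0}|\phi^\pm_\sigma(F)-\phi^\pm_\tau(F)|.$$
A subscript $z$ stands for $\sigma_z$.

**Definition.** $L$ is *uniformly stable at $z$ with angle $\theta$* if:

- $\phi^\pm_{kz}(L^k)\to-\theta/\pi$, and
- there are $\delta>0$ and $k_0$ such that, for $k\ge k_0$, $L^k$ is stable for every stability condition $\tau$ with $d(\tau,\sigma_{kz})<\delta$.

**Theorem A.** *If the dHYM equation for $L$ at $z$ has a solution, with any angle $\theta\in(0,n\pi)$, then $L$ is uniformly stable at $z$ with angle $\theta$.*

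For a subvariety $V$ of dimension $p$, put $P_V(w)=\frac1{p!}\int_V(c_1(L)-wH)^p$. Call $z$ *generic for $L$* if $\operatorname{Im}\big(P_V(z)\overline{P_X(z)}\big)\neq0$ whenever $0<\dim V<n$. This excludes countably many real algebraic curves.

**Theorem B.** *For supercritical $\theta$ the following are equivalent.*

1. *The dHYM equation for $L$ at $z$ has a solution with angle $\theta$, for some (equivalently, every) Kähler form in $c_1(H)$.*
2. *$L$ is uniformly stable at $z$ with angle $\theta$.*
3. *Along some sequence $k\to\infty$, $L^k$ is $\sigma_{kw}$-semistable for all $w$ in a fixed neighbourhood of $z$, and $\phi_{kz}(L^k)\to-\theta/\pi$.*

*If $z$ is generic for $L$, they are also equivalent to $\phi^\pm_{kz}(L^k)\to-\theta/\pi$ along some sequence.*

Both theorems rest on the next one, which assumes no equation.

**Theorem C (Morse inequality).** *For all $\omega,\alpha,z$ as above and all $t\in\mathbb R$,*
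$$\limsup_{k\to\infty}k^{-n}m_{kz,t}(L^k)\le\frac1{n!}\int_Xe^{-t\vartheta}\,\big|(\alpha-z\omega)^n\big|.\tag{1.1}$$
*Moreover,*
$$-\tfrac1\pi\max_X\vartheta\le\liminf_k\phi^-_{kz}(L^k)\le\limsup_k\phi^+_{kz}(L^k)\le-\tfrac1\pi\min_X\vartheta.\tag{1.2}$$

In mirror terms, the mass is at most the volume of the Lagrangian, and the HN phases lie between the extreme values of its angle.

Now let $X$ be toric weak Fano, $\omega$ torus-invariant and $z=ia$. As in [St1], let $W_k$ be the Landau–Ginzburg potential mirror to $ka\omega$, and $\Omega_0$ the standard volume form on $(\mathbb C^*)^n$. Let $\mathcal L_k$ be the object of the Fukaya–Seidel category represented by the SYZ sections of $L^k$.

**Corollary D.** *For $k\gg0$ the Fukaya–Seidel category of $W_k$ has a stability condition $\tau_k$ with central charge $(2\pi i)^{-n}\int e^{-W_k}\Omega_0$, such that the following hold for every $L$.*

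1. *If $L$ has a special Lagrangian SYZ section, of any phase, then $\mathcal L_k$ is $\tau_k$-stable for all large $k$.*
2. *Suppose $z$ is generic for $L$. If $\mathcal L_k$ is $\tau_k$-semistable along a sequence, with phases tending to $-\theta/\pi$ for a supercritical $\theta$, then $L$ has a special Lagrangian SYZ section.*

**Scope.** The Kähler class and $B$-field are real multiples of $H$, and $k_0$ is not effective. No converse is claimed outside the supercritical range. On surfaces, [Mä] is sharper.

### 1.3 Method

Li's stability conditions are induced from powers of an elliptic curve $E$. There, mass is subharmonic in the complexified Kähler class. At real classes it is bounded by dimensions of cohomology groups, hence by Demailly's Morse inequalities.

This gives a bound that is not sharp. We make it sharp by applying it to $L^{\boxtimes N}$, along a holomorphic disc of Kähler classes that couples the $N$ factors cyclically, and letting $N\to\infty$. This proves (1.1). Differentiating sections upgrades (1.1) to (1.2). The open mapping theorem upgrades (1.2) to stability.

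Several ingredients have precedents.

- Lemma 2.2 is modelled on the uniqueness theorem of [LMPSZ].
- Distance estimates like Lemma 3.1(a) appear in [CF].
- Inequality (3.2) is Liu's [Liu], and induction on a discriminant is used as in [BMS].
- Lemma 4.1(c) and Proposition 4.2 are scale-uniform forms of mass–Hom bounds [L+] and of support properties [Che, GRRZ].
- Differentiating sections to lower their multiplicity is a familiar device; see [EKL].

## 2. General facts

Functors are derived, and $F^\vee$ is the derived dual. Stability conditions $\sigma=(Z,\mathcal P)$ are numerical and have the support property. Thus stability of an object is an open condition, and semistable objects have finitely many stable factors. A functor *preserves phases* if it maps each $\mathcal P(\phi)$ to the corresponding $\mathcal P(\phi)$.

We use three known results.

**(F1)** [Ik, Prop. 3.3] For a triangle $A\to B\to C$, we have $m_t(B)\le m_t(A)+m_t(C)$.

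**(F2)** [Br, Thm. 7.1] Let $W$ factor through a lattice for which $\sigma$ has the support property. Suppose $|W(F)-Z(F)|\le\eta\, m_\sigma(F)$ for all $F$, with $\eta$ below an absolute constant. Then there is a stability condition $\tau$ with charge $W$ and $d(\sigma,\tau)\le\eta$. Applying (F1) to HN filtrations gives $m_{\tau,t}=(1+O_t(\eta))\,m_{\sigma,t}$.

**(F3)** [Po, Cor. 2.2.2, Thm. 3.5.1; Li, Prop. 3.4] Let $g:Y\to Y'$ be a finite map of projective manifolds.

- If a stability condition on $Y'$ satisfies $g_*\mathcal O_Y\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi)$ for all $\phi$, it induces one on $Y$ for which $g_*$ preserves phases and charges.
- If $g$ is surjective and a stability condition on $Y$ satisfies $g^*g_*\mathcal P(\phi)\subset\mathcal P(\le\phi)$ for all $\phi$, it induces one on $Y'$ for which $g^*$ preserves phases and charges.
- The groups $\operatorname{Aut}^0$ and $\operatorname{Pic}^0$ fix every stability condition.

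**Lemma 2.1.** *Let $\sigma_w$ be a continuous family of stability conditions whose charge is holomorphic in $w$. Let $h(w)$ be holomorphic. Then $\phi^+_w(F)$ and $|h(w)|\,m_{w,t}(F)$ are continuous and subharmonic.*

*Proof.* Continuity follows from (F2). It suffices to find, near each $w_0$, a subharmonic minorant that agrees with the function at $w_0$.

For $\phi^+$, take the phase of a $\sigma_{w_0}$-stable subobject of the first HN factor. This object stays stable nearby, and its phase is harmonic.

For the mass, let $F_j$ be the HN factors at $w_0$. Near $w_0$ their phases lie in disjoint short intervals, so $m_{w,t}(F)=\sum m_{w,t}(F_j)$. The function $re^{is}\mapsto re^{ts}$ is homogeneous and convex on a narrow sector, hence subadditive. So $\sum_j|h(w)Z_w(F_j)^{1-it}|$ is a minorant of the required kind. ∎

Suppose points of an $n$-dimensional manifold are semistable of phase $0$. The top cohomology sheaf of a complex maps onto some $\mathcal O_p$, and $\mathcal O_p^\vee=\mathcal O_p[-n]$. Therefore
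$$F\in\mathcal P(>0)\Rightarrow F\in D^{\le-1},\qquad F\in\mathcal P(<0)\Rightarrow F^\vee\in D^{\le n-1}.\tag{2.1}$$
It follows that sheaves and their duals have phases in $[-n,0]$. If points only have phases in $(-1,1)$, then (2.1) holds with $D^{\le0}$ and $D^{\le n}$ instead.

**Lemma 2.2.** *Let $A$ be very ample on a projective manifold, possibly disconnected, of pure dimension $n$. Let $\sigma,\tau$ have the same central charge. Assume that:*

1. *points are $\sigma$-semistable of phase $0$ and have $\tau$-phases in $(-1,1)$;*
2. *$\phi^\pm_\sigma(F(-A))\le\phi^\pm_\sigma(F)$ for all $F$;*
3. *twisting by $A$ changes $\phi_\sigma^\pm$ and $\phi_\tau^\pm$ by at most $1$.*

*Then $\sigma=\tau$.*

*Proof.* We induct on $n$. The case $n=0$ is immediate. Let $D\in|A|$ be smooth. By (3) and (F3), both conditions induce conditions on $D$, and these inherit the hypotheses. So $\sigma$ and $\tau$ assign the same phases to objects pushed forward from $D$.

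Let $F\in\mathcal P_\sigma(\phi)$ and $G\in\mathcal P_\tau(>\phi+1)$. Shift so that $\phi\in[-1,0)$. By (2.1), $F^\vee\otimes G\in D^{\le n-1}$. Serre duality and Serre vanishing give $\operatorname{Hom}(G,F(-jA))=0$ for $j\gg0$. By (2), $F(-jA)|_D$ has phases at most $\phi+1$ for $j\ge0$, so it receives no map from $G$. Descending induction on $j$ gives $\operatorname{Hom}(G,F)=0$.

Now let $G\in\mathcal P_\tau(<\phi-1)$, and shift so that $\phi\in(0,1]$. Then $G^\vee\otimes F\in D^{\le n-1}$, so $\operatorname{Hom}(F(jA),G)=0$ for $j\gg0$. For $j\ge1$ the object $F(jA)|_D[-1]$ has phases at least $\phi-1$. Descending induction gives $\operatorname{Hom}(F,G)=0$. Hence $d(\sigma,\tau)\le1$ by [Br, Lemma 6.1].

Finally, take a triangle $K\to F\to Q$ with $K\in\mathcal P_\tau(\phi,\phi+1]$ and $Q\in\mathcal P_\tau(\le\phi)$. Then $K\in\mathcal P_\sigma(>\phi-1)$ and $Q[-1]\in\mathcal P_\sigma(\le\phi)$, so $K\in\mathcal P_\sigma(\phi-1,\phi]$. If $K\neq0$, its charge lies in two disjoint half-planes. So $K=0$, and $\mathcal P_\sigma(\le\phi)\subset\mathcal P_\tau(\le\phi)$. This last argument is symmetric in $\sigma$ and $\tau$, so the slicings agree. ∎

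## 3. Powers of an elliptic curve

Let $E=\mathbb C/\mathbb Z[i]$. On $E^\ell$ let $H_j=\mathrm{pr}_j^{-1}(0)$, and let $\omega_j$ be the constant form in its class. Write $\mathcal O(x)=\mathcal O(\sum x_jH_j)$ and
$$Z_z(F)=\int e^{-\sum z_jH_j}\operatorname{ch}(F).$$
Let $\Lambda$ be the lattice of numbers $H_{j_1}\cdots H_{j_s}\operatorname{ch}_{\ell-s}(F)$. The following results of [Liu, FLZ, LMPSZ, Li] are collected in [Li, Thms. 5.1, 5.2, Lemma 2.3].

- **(L1)** There is a stability condition supported on $\Lambda$ with charge $Z_{(i,\dots,i)}$ and points of phase $0$.
- **(L2)** For a stability condition supported on $\Lambda$, all points are stable of one phase. This phase and the charge determine the condition.
- **(L3)** Every stability condition on $E^\ell$ satisfies $\phi^\pm(F(-H_j))\le\phi^\pm(F)$.

### 3.1 The family and its symmetries

**Lemma 3.1.** *For each $z\in\mathbb H^\ell$ there is a unique $\sigma_z$ supported on $\Lambda$, with charge $Z_z$ and points of phase $0$. Let $\rho$ be the hyperbolic distance.*

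- *(a) $d(\sigma_z,\sigma_{z'})\le C\rho(z,z')$ and $m_{z',t}\le e^{C_t\rho(z,z')}m_{z,t}$.*
- *(b) Twisting by $\mathcal O(x)$ carries $\sigma_z$ to $\sigma_{z+x}$. Let $[r]$ be multiplication by positive integers $r_j$ on the factors. Then $[r]_*$ preserves phases and charges from $\sigma_{r^2z}$ to $\sigma_z$, and $[r]^*$ preserves phases from $\sigma_z$ to $\sigma_{r^2z}$.*
- *(c) $\phi_z^\pm(F)$ is bounded in $z$, and nonincreasing in each $\operatorname{Re}z_j$.*
- *(d) Sign changes on the factors fix $\sigma_z$. The Fourier–Mukai transform in the $j$-th factor replaces $z_j$ by $-1/z_j$, up to rotating and rescaling the charge. Also $\phi^-_z(F)=-\phi^+_{-\bar z}(F^\vee[\ell])$.*
- *(e) Pushforward from a fibre $E^{\ell-1}\times\{q\}$ preserves phases and charges.*

*Proof.* Uniqueness is (L2). Both induction criteria in (F3) hold for any isogeny $g$, because $g_*\mathcal O$ is a sum of elements of $\operatorname{Pic}^0$ and $g^*g_*F$ is a sum of translates of $F$.

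Computing charges, we see that the set of $z$ for which $\sigma_z$ exists is invariant under the maps $z_j\mapsto r_j^2z_j+x_j$, with $r_j\in\mathbb Q^\times$ and $x_j\in\mathbb Q$, and that (b) holds on it. These maps preserve $d$ and the supremum of the mass ratios. They are hyperbolic isometries, and their orbits are dense.

By (L1) and (F2), existence and (a) hold on a small ball around $(i,\dots,i)$. Its translates cover $\mathbb H^\ell$, so existence and (a) hold everywhere.

Part (c) follows from (2.1), (L3), (b) and continuity. For (d), compute the charge of the transported condition and apply (L2).

For (e), first let $\operatorname{Im}z_\ell$ be large. By (a), twisting by a fibre moves phases by at most $1$. So (F3) induces a condition on the fibre, and (L2) identifies it. Applying $[r]_*$ gives all $z_\ell$. ∎

We now single out the last factor, with projection $p:E^{\ell-1}\times E\to E^{\ell-1}$. When the other parameters are fixed, we write $z$ for $z_\ell$ and put $y=\operatorname{Im}z$. For $\operatorname{Im}w<0$ let $\operatorname{ph}(w)=\arg(w)/\pi\in(-1,0)$.

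Let $A$ be semistable of phase $\phi$ on $E^{\ell-1}$, and let $x\in\mathbb Z$. By (b), (d) and (e), $A\boxtimes\mathcal O(x)$ is semistable. Its phase is $\phi+\operatorname{ph}(x-z)$. Indeed, the charge gives this modulo $2$, and the nonzero maps
$$A\boxtimes\mathcal O(x)\to A\boxtimes\mathcal O_q\to A\boxtimes\mathcal O(x)[1]$$
place the phase in $[\phi-1,\phi]$.

The functor $-\boxtimes\mathcal O(x)$ has right adjoint $F\mapsto p_*(F(-x))$. Its left adjoint is the shift of this by $[1]$. Hence
$$\phi^-_z(F)-1\le\phi^\pm\big(p_*(F(-x))\big)+\operatorname{ph}(x-z)\le\phi^+_z(F).\tag{3.1}$$

Write $Z_z(F)=Z_0(F)-zZ_\infty(F)$ and $\operatorname{disc}(F)=\operatorname{Im}\big(\overline{Z_0(F)}Z_\infty(F)\big)$. Let $F$ be semistable, and put $c=Z_\infty(F)/Z_z(F)$. By (3.1),
$$\operatorname{Im}\big((x-z)Z_x(F)/Z_z(F)\big)\le0$$
for $x\in\mathbb Z$. Using $[r]^*$ and continuity, this holds for all real $x$. With $u=x-\operatorname{Re}z$, it reads
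$$u^2\operatorname{Im}c-2uy\operatorname{Re}c+y-y^2\operatorname{Im}c\ge0.$$
The discriminant of this quadratic in $u$ is nonpositive, which gives
$$\operatorname{disc}(F)=|Z_z(F)|^2\big(\operatorname{Im}c-y|c|^2\big)\ge0.\tag{3.2}$$

### 3.2 Exterior products

**Proposition 3.2.** *Let $F$ and $G$ be semistable on $E^\ell$ and $E^{\ell'}$. Then $F\boxtimes G$ is semistable for the concatenated parameters, and phases add. Consequently $m_t(F\boxtimes G)=m_t(F)\,m_t(G)$ for all objects.*

*Proof.* Fix $G$ semistable of phase $\psi$. By duality it suffices to prove
$$w_F:=\phi^+(F\boxtimes G)-\psi-\phi^+(F)\le0\quad\text{for all }F\neq0.$$
We induct on $\ell$, the case $\ell=0$ being trivial. By continuity we may take $z_1,\dots,z_{\ell-1}\in\mathbb Q(i)$. Then $\operatorname{disc}$ takes values in a discrete subgroup of $\mathbb R$. We vary $z=z_\ell$.

*Step 1. For $R\ge1$ we claim*
$$\phi^+_z(F\boxtimes G)-\psi\le\phi^+_{z-2Ry}(F)+2/R.\tag{3.3}$$

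Take the terms $j=0,1,2$ of a left resolution of $\mathcal O_\Delta$ on $E\times E$, where the $j$-th term is a sum of copies of $\mathcal O(-c_j)\boxtimes\mathcal O(-c_j)$. Since $\operatorname{Ext}^3$ of sheaves vanishes on a surface, $\mathcal O_\Delta$ is a direct summand of this three-term complex.

Dualise, using $\mathcal O_\Delta^\vee=\mathcal O_\Delta[-1]$, and twist by $\mathcal O(-x)\boxtimes\mathcal O(x)$. This shows that $F$ is a summand of an iterated extension of the objects
$$p_*(F(c_j-x))\boxtimes\mathcal O(x+c_j)[1-j].$$
Apply the induction hypothesis, and then (3.1) at $z'=z-2Ry$. We get
$$\phi^+_z(F\boxtimes G)-\psi\le\phi^+_{z'}(F)+\max_j\big[-\operatorname{ph}(x-c_j-z')+\operatorname{ph}(x+c_j-z)+1\big].$$
After pulling back by $[r]$ we may assume $y\ge2(1+\max|c_j|)$. Take $x$ within $1$ of $\operatorname{Re}z-Ry$. The bracket is then at most $2/R$, which proves (3.3).

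*Step 2. A bounded continuous subharmonic function $u$ on $\mathbb H$ with $0\le u\le\max(w_F,0)$ vanishes.*

By (3.3), $u(s+iy)\le2/R+e_y(s)$, where
$$e_y(s)=\phi^+_{s-2Ry+iy}(F)-\phi^+_{s+iy}(F).$$
By Lemma 3.1(c), $e_y\ge0$ and $\int_{\mathbb R}e_y\le C_FRy$. Bound $u$ at a given point by its Poisson integral over the line of height $y$. Let $y\to0$, and then $R\to\infty$.

*Step 3. Conclusion.*

Suppose the claim fails. Then $w_F(z)>0$ for some $z$ and some $\sigma_z$-semistable $F$. By (3.2) we can choose such a pair with $\operatorname{disc}(F)$ minimal. Let $\Omega\subset\mathbb H$ be the closed set where $F$ is semistable.

At a point of $\partial\Omega$, let $F_j$ be the stable factors of $F$. Write $Z(F_j)=\mu_jZ(F)$, so that $\sum\mu_j=1$ and $c(F)=\sum\mu_jc(F_j)$. The $c(F_j)$ are not all equal. Otherwise the $F_j$ would keep equal phases nearby, and the point would be interior to $\Omega$.

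The function $c\mapsto\operatorname{Im}c-y|c|^2$ is strictly concave and is nonnegative at each $c(F_j)$. Hence $\operatorname{disc}(F_j)<\operatorname{disc}(F)$ for every $j$. By minimality, $w_F\le0$ on $\partial\Omega$.

In the interior of $\Omega$ the phase of $F$ is harmonic, so $w_F$ is subharmonic there by Lemma 2.1. Thus $u=1_\Omega\max(w_F,0)$ is bounded, continuous, subharmonic and nonzero. This contradicts Step 2.

For the last assertion, represent the HN filtrations of $F$ and $G$ by filtered complexes. The product filtration, ordered by total phase, is then the HN filtration of $F\boxtimes G$. ∎

### 3.3 Mass near the real boundary

**Lemma 3.3.** *Let $F_q$ be the restriction of $F$ to $E^{\ell-1}\times\{q\}$. For $x\in\mathbb Z$,*
$$m_{z,t}(F)\le m_t\big(p_*(F(-x))\big)+C_t(1+|z-x|)\sum_{q\in E[2]}m_t(F_q).$$

*Proof.* By twisting we may take $x=0$. Let $\varpi:E\to E/\{\pm1\}=\mathbb P^1$, with $0$ and $\infty$ among the branch points. For $\lambda\in\mathbb C$ consider the pencil of divisors
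$$D_\lambda=\{(e,e'):\varpi(e')=\lambda\varpi(e)\}\subset E\times E.$$
Let $\Phi_\lambda$ be the transform of $F$, in the last factor, with kernel $\mathcal O_{D_\lambda}$. For $\lambda\ne0$ we have $\Phi_\lambda=\varpi^*\lambda_*\varpi_*F$.

The divisor $D_1$ is the union of the graphs of $\pm1$, which meet transversally over $E[2]$. This has two consequences. First, there is a triangle
$$\Phi_1\to F\oplus(-1)^*F\to\bigoplus_{q\in E[2]}F_q\boxtimes\mathcal O_q,$$
so
$$2m_t(F)\le m_t(\Phi_1)+\sum_qm_t(F_q).\tag{3.4}$$
Second, $\varpi^*\varpi_*F$ is an extension of $F$ and a negative twist of $(-1)^*F$. By (L3) and (F3), $\sigma_z$ descends to $E^{\ell-1}\times\mathbb P^1$, where it is $\mathbb C^*$-invariant. Hence $m_t(\Phi_\lambda)=m_t(\Phi_1)$ for $\lambda\ne0$.

We claim that $m_t(\Phi_1)\le m_t(\Phi_0)$. Since the $D_\lambda$ form a pencil, $\Phi_\lambda=\operatorname{Cone}(u-\lambda v)$ for fixed maps $u,v:A\to B$. For an $r\times r$ matrix $S$, consider the cone of
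$$u\otimes1-v\otimes S:A^r\to B^r.$$
For the cyclic permutation matrix, this cone is $\bigoplus_{\lambda^r=1}\Phi_\lambda$. For the nilpotent Jordan block, it is an iterated extension of $r$ copies of $\Phi_0$. The two maps agree on a summand $A^{r-1}$. So the octahedral axiom and (F1) give
$$r\,m_t(\Phi_1)\le r\,m_t(\Phi_0)+m_t(A)+m_t(A[1]).$$
Letting $r\to\infty$ proves the claim.

Finally, $D_0=2(E\times q_0)+2(q_\infty\times E)$ with $q_0,q_\infty\in E[2]$. So $\Phi_0$ is an iterated extension of two copies of $p_*F\boxtimes\mathcal O_{q_0}$ and two copies of $F_{q_\infty}\boxtimes\mathcal O(-2)$. Therefore
$$m_t(\Phi_0)\le2m_t(p_*F)+2e^{\pi|t|}|z+2|\,m_t(F_{q_\infty}).$$
Combine this with (3.4) and the claim. ∎

Let $\gamma$ be a real $(1,1)$-form on a compact manifold $Y$ of dimension $n$. Let $\operatorname{ind}\gamma$ be its number of negative eigenvalues, and put
$$\mathcal M_t(\gamma)=\frac1{n!}\int_Ye^{-\pi t\operatorname{ind}\gamma}|\gamma^n|,\qquad h_t(F)=\sum_qe^{-\pi tq}\dim H^q(F).$$
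The quantity $\mathcal M_t(\gamma)$ is continuous in $\gamma$. Demailly's Morse inequalities [De] give
$$\limsup_k k^{-n}h_t(A^k\otimes A')\le\mathcal M_t(\gamma)$$
for line bundles $A,A'$ and any smooth closed $\gamma\in c_1(A)$.

**Lemma 3.4.** *Let $g:Y\to E^\ell$ be a map from a projective manifold of pure dimension $n$. Let $L$ be a line bundle on $Y$ and $\alpha\in c_1(L)$. Then*
$$m_{kz,t}(g_*L^k)\le Ck^n\prod_j(1+|z_j|)\qquad(k\ge1,\ z\in\mathbb H^\ell),$$
*and for $x\in\mathbb R^\ell$,*
$$\limsup_{z\to x}\ \limsup_{k\to\infty}\ k^{-n}m_{kz,t}(g_*L^k)\le\mathcal M_t\Big(\alpha-\sum_jx_jg^*\omega_j\Big).$$

*Proof.* For $J\subset\{1,\dots,\ell\}$ and $q\in E[2]^J$, let $Y_{J,q}\subset Y$ be the locus where the $J$-coordinates of $g$ equal $q$. After a general translation, which changes no masses, these equations are transverse. So $Y_{J,q}$ is empty or smooth of dimension $n-|J|$.

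Apply Lemma 3.3 in each coordinate. For $\xi\in\mathbb Z^\ell$ this gives
$$m_{kz,t}(g_*L^k)\le h_t(L^k(-\xi))+C\sum_{J\ne\emptyset,\,q}\ \prod_{j\in J}(1+|kz_j-\xi_j|)\;h_t\big(L^k(-\xi)|_{Y_{J,q}}\big).$$
Taking $\xi=0$ gives the first claim.

For the second, take $\xi=\lfloor kx'\rfloor$ with $x'$ rational and close to $x$. Apply Demailly's inequalities on $Y$ and on each $Y_{J,q}$, in each residue class of $k$ modulo a denominator of $x'$. For $z$ near $x$, the inner limit is at most
$$\mathcal M_t\Big(\alpha-\sum_j x'_jg^*\omega_j\Big)+C|z-x'|,$$
with $C$ locally uniform in $x'$. Let $z$ and $x'$ tend to $x$. ∎

## 4. Li's stability conditions

From now on, a scalar $z$ used as a parameter on $E^\ell$ means $(z,\dots,z)$. Let
$$\varpi:E^M\to\operatorname{Sym}^M(E/\{\pm1\})=\mathbb P^M$$
be the quotient map. It satisfies $\varpi^*\mathcal O(1)=\mathcal O(2,\dots,2)$.

Let $f':X\to\mathbb P^{M'}$ be an embedding with $f'^*\mathcal O(1)=\mathcal O(dH)$. For $\operatorname{Im}z\gg0$ there is a stability condition $\sigma^{f'}_z$ on $X$ with the following property [Li, Thms. 6.3, 6.5; L+, Thm. 6.2]. The functor $\varpi^*f'_*$ preserves phases from $\sigma^{f'}_z$ to $\sigma_{2z/d}$, and multiplies charges by $\deg\varpi$.

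The charge of $\sigma_z^{f'}$ is $\int e^{-zH}\operatorname{ch}(F)\gamma_{f'}$. Points are semistable of phase $0$. Parts (a) and (c) of Lemma 3.1 carry over, and twisting by $dH$ replaces $z$ by $z+d$. Our $\sigma_z$ is $\sigma_z^f$.

**Lemma 4.1.** *Fix $z$, a coherent sheaf $G$ and a line bundle $A$ on $X$. There is $C$ such that, for all large $k$ and all $F\ne0$:*

- *(a) $\phi^-_{kz}(F\otimes G)\ge\phi^-_{kz}(F)-C/k$ and $\phi^+_{kz}(F\otimes G^\vee)\le\phi^+_{kz}(F)+C/k$;*
- *(b) $m_{kz}(F\otimes A^j)\le Cm_{kz}(F)$ for $|j|\le k$;*
- *(c) $\sum_q\dim H^q(X,F)\le Cm_{kz}(F)$.*

*Proof.* (a) Truncating a resolution shows that $G$ is a summand of a finite complex, in nonpositive degrees, of sums of bundles $\mathcal O(-c)$. Each such twist moves phases by $O(1/k)$. This gives the first inequality, and the second follows by adjunction.

(b) Put $\mathcal K_0=A^j$. We construct exact sequences of vector bundles
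$$0\to\mathcal K_{l+1}\to\mathcal O(-c_l)^{\operatorname{rk}\mathcal K_l+n}\to\mathcal K_l\to0\qquad(0\le l\le n)$$
with $0\le c_l\le Ck$. A globally generated bundle of rank $r$ is generated by $r+n$ sections. So we only need $\mathcal K_l(c_l)$ to be globally generated.

This is easy to arrange for $l=0$. For $l\ge1$, the bundle $\mathcal K_l^\vee$ is globally generated of rank $n$, and
$$\mathcal K_l=\Lambda^{n-1}\mathcal K_l^\vee\otimes\det\mathcal K_l.$$
Here $\det\mathcal K_l$ is $A^{\pm j}$ twisted by $O(k)$ copies of $H$, so some $c_l=O(k)$ works.

Since $\operatorname{Ext}^{n+1}$ of sheaves vanishes, $A^j$ is a summand of a complex built from boundedly many $\mathcal O(-c_l)$. Each of these twists changes mass by a bounded factor, by Lemma 3.1(a). Now apply (F1).

(c) First let $F'$ be an object on $E^M$, with the parameter in a compact set. Let $\widehat{F'}$ be its Fourier–Mukai transform. Then $R\Gamma(F')\otimes\mathcal O_0=\widehat{F'}\otimes\mathcal O_0$. The Koszul resolution of $\mathcal O_0$ and Lemma 3.1(a),(b),(d) give $h_0(F')\le Cm(F')$.

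Apply this to $F'=[r]_*\varpi^*f_*F$, with $r=\lfloor\sqrt k\rfloor$ and parameter $2kz/r^2$. The mass of $F'$ is $\deg\varpi\cdot m_{kz}(F)$, and its cohomology contains that of $F$ as a summand. ∎

**Proposition 4.2.** *Fix $z$. Let $\gamma_k$ be a bounded sequence in the subalgebra of $H^*(X,\mathbb C)$ generated by divisors, with degree-zero term tending to $1$. For large $k$ there are stability conditions $\tau_k$ with charge*
$$F\mapsto\int_X e^{-kzH}\operatorname{ch}(F)\gamma_f\gamma_k,$$
*such that $d(\tau_k,\sigma_{kz})\to0$ and $m_{\tau_k,t}/m_{kz,t}\to1$ uniformly on objects.*

*The same two limits hold for $\tau_k=\sigma^{f'}_{kz}$, for any embedding $f'$ as above.*

*Proof.* Let $D_1,\dots,D_j$ be divisors. The polynomial
$$s\mapsto Z_{kz}\Big(F\otimes\mathcal O\big(k\textstyle\sum s_iD_i\big)\Big)$$
has degree at most $n$. By Lemma 4.1(b), it is bounded by $Cm_{kz}(F)$ on $\{0,\dots,n\}^j$. So its coefficient of $s_1\cdots s_j$ is bounded in the same way:
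$$\Big|\int_X e^{-kzH}\operatorname{ch}(F)\gamma_fD_1\cdots D_j\Big|\le Ck^{-j}m_{kz}(F).$$
This gives the support property for the lattice of numbers $\int\operatorname{ch}(F)\gamma_fD_1\cdots D_j$. It also shows that (F2) applies with $\eta\to0$. This proves the first statement.

For the second, take $\gamma_k=\gamma_{f'}/\gamma_f$, which is a polynomial in $H$. Lemma 2.2, with $\sigma=\sigma^{f'}_{kz}$ and $A=dH$, gives $\tau_k=\sigma^{f'}_{kz}$ for large $k$. ∎

## 5. Proof of the Morse inequality (1.1)

### 5.1 The flat case

**Proposition 5.1.** *Let $Y\subset E^M$ be smooth of pure dimension $n$, and let $\omega_0=\sum\omega_j$. Let $L$ be a line bundle on $Y$ and $\alpha\in c_1(L)$, with angle $\vartheta$ relative to $\omega_0|_Y$ and $z=b+ia$. Regard $L^k$ as a sheaf on $E^M$. Then*
$$\mu:=\limsup_kk^{-n}m_{kz,t}(L^k)\ \le\ I:=\frac1{n!}\int_Ye^{-t\vartheta}|(\alpha-z\omega_0)^n|.$$

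*Proof.* Fix $N$ and work on $(E^M)^N$, whose tangent space is $\mathbb C^N\otimes\mathbb C^M$. Identify constant real $(1,1)$-forms with Hermitian matrices, so that the standard form is the identity. Let $\alpha_N=\sum\mathrm{pr}_j^*\alpha$ on $Y^N$.

*Step 1. A unitary change of coordinates.*

Let $V\in U(N)$ have entries in $\mathbb Q(i)$. Such matrices are dense, by the Cayley transform. Choose an integer $r>0$ clearing denominators. Then $g=rV\otimes1$ is an isogeny, and it multiplies the standard form by $r^2$.

By (F3), $\sigma_{kz/r^2}$ induces through $g_*$ a stability condition with charge $Z_{kz}$. For large $k$ this condition is $\sigma_{kz}$, by Lemma 2.2 with $A=g^*\mathcal O(3,\dots,3)$. Put $F_k=g_*\big((L^k)^{\boxtimes N}\big)$. Proposition 3.2 gives
$$m_{kz/r^2,t}(F_k)=m_{kz,t}(L^k)^N.$$

*Step 2. A holomorphic disc.*

Let $u_1,\dots,u_N$ be the $N$-th roots of unity. For $|w|<1$, define $z(w)\in\mathbb H^{MN}$ by giving all coordinates in the $j$-th block the value
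$$b+ia\,\frac{1+wu_j}{1-wu_j}.$$
Put
$$v_k(w)=k^{-nN}\,|1-w^N|^M\,m_{kz(w)/r^2,t}(F_k).$$
These functions are subharmonic by Lemma 2.1 and uniformly bounded by Lemma 3.4. By Step 1, $\limsup v_k(0)=\mu^N$.

Set
$$U=V^*\operatorname{diag}(u_j)V\otimes1,\qquad\zeta(w)=i(1+wU)(1-wU)^{-1}.$$
For $|w|=1$ and $w^N\ne1$, the matrix $\zeta(w)$ is Hermitian. So $\gamma_w=\alpha_N-(b+a\zeta(w))|_{Y^N}$ is a real form.

Apply the submean inequality to $v_k$ on a circle of radius less than $1$. Let $k\to\infty$, and then let the radius tend to $1$, using Fatou's lemma both times. Lemma 3.4 gives
$$\mu^N\le\frac1{2\pi}\int_{|w|=1}|1-w^N|^M\,\mathcal M_t(\gamma_w)\,|dw|.\tag{5.1}$$

*Step 3. A determinant identity.*

Fix $(y_1,\dots,y_N)\in Y^N$. Let $T=\bigoplus T_{y_j}Y$, and let $P$ be the orthogonal projection onto $T$. Let $A$ be the Hermitian endomorphism of $T$ representing $(\alpha_N-b)/a$. Then $\gamma_w$ is represented by $a(A-P\zeta(w)|_T)$.

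Let $C$ equal $(A+i)(A-i)^{-1}$ on $T$ and the identity on $T^\perp$. It is unitary and block diagonal, with blocks $C_1,\dots,C_N\in U(M)$. We have
$$\zeta=i+2iwU(1-wU)^{-1},\qquad C=1+2i(A-i)^{-1}P.$$
Therefore
$$\det\big(A-P\zeta(w)|_T\big)=\det(A-i)\,\frac{\det(1-wCU)}{\det(1-wU)},\qquad\det(1-wU)=(1-w^N)^M.\tag{5.2}$$

In particular, the integrand of (5.1) is bounded uniformly in $V$ and $w$. For each $w$ with $w^N\neq1$ it is continuous in $V$. By dominated convergence, (5.1) holds for every $V\in U(N)$.

*Step 4. The cyclic shift.*

Take $V$ to be the Fourier matrix, so that $U$ permutes the $N$ blocks cyclically. Then
$$\det(1-wCU)=\det(1-w^N\Pi),$$
where $\Pi\in U(M)$ is the product of the $C_j$ in cyclic order.

So the numerator and denominator of the fraction in (5.2) are each a product of $M$ factors $1-w^N\nu$ with $|\nu|=1$. On the open disc, each factor has positive real part and modulus at most $2$. Along a radius, the argument of (5.2) therefore differs from its initial value by at most $M\pi$.

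For $|w|<1$, the matrix $\zeta(w)$ has positive definite imaginary part. So the eigenvalues of $A-P\zeta(w)|_T$ lie in the lower half-plane, and the sum of their arguments is a continuous argument of the determinant. At $w=0$ this sum is $-\sum_j\vartheta(y_j)$. At a boundary point where $\gamma_w$ is nondegenerate, it tends to $-\pi\operatorname{ind}\gamma_w$. At such a point we obtain
$$\Big|\pi\operatorname{ind}\gamma_w-\sum_j\vartheta(y_j)\Big|\le M\pi,\qquad|1-w^N|^M\,\big|\det(A-P\zeta|_T)\big|\le2^M|\det(A-i)|.$$
Degenerate points contribute nothing to $\mathcal M_t$. Integrating over $Y^N$ and using (5.1) gives
$$\mu^N\le2^Me^{\pi M|t|}\,I^N.$$
The constant is independent of $N$. Take $N$-th roots and let $N\to\infty$. ∎

### 5.2 Arbitrary Kähler forms

Let $T_M$ be the Kähler form on the complement of the branch divisor in $\mathbb P^M$ defined by $\varpi^*T_M=2\omega_0$.

**Lemma 5.2.** *There are embeddings $f_\nu:X\to\mathbb P^{M_\nu}$, with $f_\nu^*\mathcal O(1)=\mathcal O(d_\nu H)$, such that $\varpi^{-1}(f_\nu X)$ is smooth and*
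$$\omega^{(\nu)}:=d_\nu^{-1}f_\nu^*T_{M_\nu}\to\omega\quad\text{almost everywhere}.$$

*Proof.* It suffices to approximate $\omega$ in measure. By Tian's theorem [Ti], $\omega$ is a uniform limit of forms $d^{-1}h^*\omega_{FS}$, where $h:X\to\mathbb P^M$ is an embedding by sections of $dH$. So we may assume that $\omega$ has this form.

Computing on $E^M$ gives $\int T_M\wedge\omega_{FS}^{M-1}=1$. Hence at each point $g^*T_M$ is integrable in $g\in U(M+1)$, and its Haar average is $\omega_{FS}$. Choose $g_1,g_2,\dots$ independently at random. By the strong law of large numbers and Fubini's theorem, almost surely
$$\frac1{dR}\sum_{j=1}^R(g_jh)^*T_M\to\omega\quad\text{almost everywhere on }X.$$

View $\mathbb P^M$ as the space of binary forms of degree $M$. Define $h_R:X\to\mathbb P^{MR}$ as the product of the forms $g_1h,\dots,g_Rh$. It is given by sections of $dRH$. Almost surely its image is not contained in the branch divisor, and then
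$$h_R^*T_{MR}=\sum_j(g_jh)^*T_M.$$

Once $MR\ge2n+1$, a small general perturbation of these sections gives an embedding. By Kleiman transversality, a further small projective transformation makes its preimage under $\varpi$ smooth. Small perturbations change $h_R^*T_{MR}$ arbitrarily little in measure. ∎

Apply Proposition 5.1 to $Y=\varpi^{-1}(f_\nu X)$, with the pullbacks of $L$ and $\alpha$ and the parameter $2z/d_\nu$. Divide by $\deg\varpi$, and use Proposition 4.2 to replace $\sigma^{f_\nu}$ by $\sigma^f$. This gives (1.1) with $\omega^{(\nu)}$ in place of $\omega$.

The integrands are bounded by $C(\omega+\omega^{(\nu)})^n$. These dominating forms converge almost everywhere to $C(2\omega)^n$. They all have the same integral as this limit, as one computes in cohomology on $Y$. The generalised dominated convergence theorem now gives (1.1). ∎

## 6. From mass to phases: proof of (1.2)

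In this section $\mathcal P$, $\phi^\pm$ and $m$ refer to $\sigma_{kz}$. Fix a small $\varepsilon>0$. Constants $C$ are independent of $k$ and $\varepsilon$.

Fix $\psi<-\max\vartheta/\pi$. Take the triangle $K\to L^k\to Q$ with $K\in\mathcal P(>\psi)$ and $Q\in\mathcal P(\le\psi)$.

*Step 1. The object $Q$ has small mass.*

For $t<0$ we have $e^{\pi t\psi}m(Q)\le m_t(L^k)$. By (1.1),
$$\limsup_k k^{-n}m(Q)\le\frac1{n!}\int_Xe^{-t(\vartheta+\pi\psi)}|(\alpha-z\omega)^n|.$$
Letting $t\to-\infty$ gives $m(Q)=o(k^n)$.

*Step 2. A section of low degree.*

Call $s\in H^0(\mathcal O(j))$ *$\chi$-good* if $s:L^k\to L^k(j)$ factors through an object of $\mathcal P(\ge\chi)$. The $\chi$-good sections form a homogeneous ideal.

Let $e=\lfloor\varepsilon k\rfloor$. By Lemma 4.1(b),(c) and Step 1, for large $k$,
$$\dim\operatorname{Hom}(L^k(-e),Q)\le Cm(Q)<\dim H^0(\mathcal O(e)).$$
So for some $s\ne0$ the composite $L^k(-e)\xrightarrow{s}L^k\to Q$ vanishes. Then $s$ factors through $K$. After twisting by $\mathcal O(e)$, we see that $s$ is $(\psi-C\varepsilon)$-good.

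*Step 3. Differentiation.*

Let $s\in H^0(\mathcal O(j))$ be $\chi$-good. Let $\mathcal D:\mathcal O(j)\to\mathcal O(j')$ be a first-order differential operator. We claim that $\mathcal Ds$ is $(\chi-C/k)$-good, with $C$ independent of $j$, $j'$ and $\mathcal D$.

Factor $s$ as $\mathcal O\to G\otimes L^{-k}\to\mathcal O(j)$, with $G\in\mathcal P(\ge\chi)$. Apply the jet functor $J^1$, whose kernel on $X\times X$ is $\mathcal O/I_\Delta^2$. Then $\mathcal Ds$ is the composite of the $\mathcal O$-linear maps
$$\mathcal O\xrightarrow{j^1(1)}J^1\mathcal O\to J^1(G\otimes L^{-k})\to J^1\mathcal O(j)\xrightarrow{\mathcal D}\mathcal O(j').$$
The object $L^k\otimes J^1(G\otimes L^{-k})$ is an extension of $G$ and $G\otimes\Omega^1_X$. Lemma 4.1(a) proves the claim.

Fix $c\ge1$ with $T_X(c-1)$ globally generated. For $v\in H^0(T_X(c-1))$ and $l\in H^0(\mathcal O(1))$, the formula
$$\mathcal Ds=\langle v,\ l\,ds-j\,s\,dl\rangle$$
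defines a first-order operator $\mathcal O(j)\to\mathcal O(j+c)$. If $s\ne0$ vanishes at a point, one of these operators lowers its order of vanishing there by one.

The section from Step 2 vanishes to order at most $eH^n$ at every point. So at most $eH^n$ differentiations produce a $(\psi-C\varepsilon)$-good section that is nonzero at any given point. Multiply by linear forms to reach the common degree $e'=e(1+cH^n)\le C\varepsilon k$.

The $(\psi-C\varepsilon)$-good sections of degree $e'$ thus have no base point. Choose $n+1$ of them with no common zero.

*Step 4. The Koszul complex.*

These sections give a surjection $\kappa:L^k(-e')^{n+1}\to L^k$, which factors through an object of $\mathcal P(\ge\psi-C\varepsilon)$.

Suppose $\phi^-(L^k)<\psi-C\varepsilon$. Then the nonzero map from $L^k$ to its last HN factor kills $\kappa$, so it factors through $\operatorname{Cone}(\kappa)$. By exactness of the Koszul complex, this cone is an iterated extension of copies of
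$$L^k(-je')[j-1],\qquad2\le j\le n+1.$$
Its phases are therefore at least $\phi^-(L^k)+1-C\varepsilon$. For small $\varepsilon$ it has no nonzero map to the last HN factor, which is a contradiction.

So $\phi^-(L^k)\ge\psi-C\varepsilon$ for large $k$. Letting $\varepsilon\to0$ and $\psi\to-\max\vartheta/\pi$ proves the lower bound.

*The upper bound.*

Take $\psi>-\min\vartheta/\pi$. Letting $t\to+\infty$ in (1.1) gives $m(K)=o(k^n)$. Serre duality and Lemma 4.1 give $\dim\operatorname{Hom}(K,L^k(e))\le Cm(K)$. So some nonzero $s:L^k\to L^k(e)$ factors through $Q$.

Step 3 works with $\mathcal P(\le\chi)$ in place of $\mathcal P(\ge\chi)$, each derivative now raising $\chi$ by $C/k$. It gives a nowhere vanishing map $L^k\to L^k(e')^{n+1}$ that factors through $\mathcal P(\le\psi+C\varepsilon)$.

If $\phi^+(L^k)>\psi+C\varepsilon$, the first HN factor of $L^k$ has a nonzero map to the fibre of this map. The fibre is built from copies of $L^k(je')[1-j]$ with $2\le j\le n+1$. So its phases are at most $\phi^+(L^k)-1+C\varepsilon$, again a contradiction. This completes the proof of Theorem C. ∎

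## 7. Proof of Theorem A

Suppose $\vartheta\equiv\theta$ at $z$. Consider the map
$$(u,\theta')\mapsto\vartheta(\alpha+i\partial\bar\partial u)-\theta'.$$
Its linearisation in $u$ is a second-order scalar elliptic operator with no zeroth-order term, and it has index $0$. By the maximum principle, its kernel consists of the constants and its image contains no nonzero constant.

The implicit function theorem therefore gives a dHYM solution at every $w$ near $z$, with a continuous angle $\theta(w)$. Integrating the equation and applying (1.2), we get
$$P_X(w)\in\mathbb R_{>0}\,e^{-i\theta(w)},\qquad\phi^\pm_{kw}(L^k)\to-\theta(w)/\pi.\tag{7.1}$$
Put $\phi_0=-\theta/\pi$.

**Claim.** *There is $\delta>0$ such that, for large $k$, there is no triangle $K\to L^k\to Q$ with $K$ and $Q$ nonzero objects of $\mathcal P_{kz}[\phi_0-3\delta,\phi_0+3\delta]$.*

Suppose not. Then such triangles exist along a sequence with $k\to\infty$ and $\delta\to0$. By Lemma 3.1(a), there is a fixed disc $B$ around $z$ with the following property. For $w\in B$, all $\sigma_{kw}$-phases of $K$, $Q$ and $L^k$ eventually lie within $1/4$ of $\phi_0$.

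The triangles $Q[-1]\to K\to L^k$ and $L^k\to Q\to K[1]$ then give
$$\phi^+_{kw}(K)\le\phi^+_{kw}(L^k),\qquad\phi^-_{kw}(Q)\ge\phi^-_{kw}(L^k)\qquad(w\in B).\tag{7.2}$$

The polynomials $w\mapsto Z_{kw}(K)/|Z_{kz}(K)|$ have degree at most $n$. They are bounded on $B$, by the mass estimate in Lemma 3.1(a). A subsequence converges to a polynomial $P$ with $P(z)=e^{-i\theta}$.

By (7.1) and (7.2), $P/P_X$ maps $B$ into the closed lower half-plane. Its value at $z$ is positive real. By the open mapping theorem, $P/P_X$ is a positive constant.

Now compare coefficients of $w^n$. The coefficient in $Z_{kw}(K)$ is $k^n\operatorname{rk}K$ times the coefficient in $P_X$, which is nonzero. So $\operatorname{rk}K>0$ far along the subsequence.

The same argument with the upper half-plane gives $\operatorname{rk}Q>0$ along a further subsequence. But these ranks are integers with sum $1$. This proves the Claim.

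Finally, let $d(\tau,\sigma_{kz})<\delta$ and suppose $L^k$ is not $\tau$-stable. Its HN filtration, or a proper subobject of the same phase, gives a triangle $K\to L^k\to Q$ with $K,Q\ne0$. Their $\tau$-phases lie in $[\phi^-_\tau(L^k),\phi^+_\tau(L^k)]$. So their $\sigma_{kz}$-phases lie within $2\delta+o(1)$ of $\phi_0$. For large $k$ this contradicts the Claim. ∎

## 8. Proofs of Theorem B and Corollary D

We use the numerical criterion of Chu–Lee–Takahashi [CLT, Cor. 1.5], which builds on [Ch]. In our notation it reads as follows.

> Let $\theta\in(0,\pi)$ and $P_X(z)\in\mathbb R_{>0}e^{-i\theta}$. If $\operatorname{Im}(P_V(z)/P_X(z))>0$ for every subvariety $V$ with $0<\dim V<n$, then $\vartheta\equiv\theta$ is solvable for every Kähler form in $c_1(H)$.

**Proof of Theorem B.** Theorem A gives (1)⇒(2), and Lemma 3.1(a) gives (2)⇒(3).

Suppose that $\phi^\pm_{kw}(L^k)\to-\theta'/\pi$ along a sequence, for some $w$ and some $\theta'\in(0,\pi)$. Lemma 4.1(b),(c) gives
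$$\dim H^0(\mathcal O(k))\le Cm_{kw}(L^k),$$
so the mass is at least $ck^n$ for some $c>0$. Hence
$$P_X(w)=\lim k^{-n}Z_{kw}(L^k)\in\mathbb R_{>0}e^{-i\theta'}.$$

Let $V$ have dimension $p$. By Lemma 4.1(a) and (2.1), the sheaf $L^k\otimes\mathcal O_V$ has phases in $[-\theta'/\pi-o(1),0]$. Its charge divided by $k^p$ tends to $P_V(w)$. So $P_V(w)$ lies in the closed sector of arguments $[-\theta',0]$, and
$$\operatorname{Im}\big(P_V(w)/P_X(w)\big)\ge0.\tag{8.1}$$

Assume (3) with $\theta\in(0,\pi)$. By Lemma 3.1(a), the argument above applies at every $w$ near $z$, after passing to a subsequence. For $p<n$ the function $P_V/P_X$ is nonconstant, because the two polynomials have different degrees. By the open mapping theorem, (8.1) is strict at $z$. The criterion gives (1) for every Kähler form.

If $z$ is generic, (8.1) at $z$ alone is already strict. This proves the last assertion for $\theta\in(0,\pi)$.

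For angles $\theta'\in((n-1)\pi,n\pi)$, use $L^k\otimes\mathcal O_V^\vee$ instead. Its phases lie in $[-n,-\theta'/\pi+o(1)]$, and its normalised charge tends to $(-1)^{n-p}P_V(w)$. So $(-1)^p\overline{P_V(w)}$ lies in the sector of arguments $[-(n\pi-\theta'),0]$. This is (8.1) for $L^{-1}$ at $-\bar w$.

As before, we obtain a solution for $L^{-1}$ at $-\bar z$ with angle $n\pi-\theta$. Its negative is a solution for $L$ at $z$ with angle $\theta$. ∎

**Proof of Corollary D.** We use three known facts, recalled with references in [St1, §§1, 2, 5].

- Toric homological mirror symmetry identifies $D^b(X)$ with the Fukaya–Seidel category of $W_k$, and sends $L^k$ to $\mathcal L_k$.
- The SYZ section of a torus-invariant metric is special Lagrangian exactly when the metric is dHYM [LYZ].
- By Iritani's $\widehat\Gamma$-theorem [Ir] and Fang's compatibility theorem [Fg], the normalised period of the mirror of $F$ is $\int_Xe^{-ikaH}\operatorname{ch}(F)\gamma_k'$. Here $\gamma_k'$ converges to a class with degree-zero term $1$.

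The cohomology of a toric manifold is generated by divisors. So Proposition 4.2, with $\gamma_k=\gamma'_k/\gamma_f$, gives stability conditions $\tau_k$ with exactly this charge and with $d(\tau_k,\sigma_{kz})\to0$.

Part (1) follows from Theorem A. Part (2) follows from the last assertion of Theorem B, since the solution is unique by the maximum principle and hence torus-invariant. ∎

## References

- [BMS] A. Bayer, E. Macrì, P. Stellari, *The space of stability conditions on abelian threefolds, and on some Calabi–Yau threefolds*, Invent. Math. 206 (2016).
- [Br] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).
- [Ch] G. Chen, *The J-equation and the supercritical deformed Hermitian–Yang–Mills equation*, Invent. Math. 225 (2021).
- [Che] Y. Cheng, *A remark on the full support property*, arXiv:2608.14540.
- [CF] Y. Cheng, S. Feyzbakhsh, *Stability conditions on threefolds*, arXiv:2607.04788.
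- [CLT] J. Chu, M.-C. Lee, R. Takahashi, *A Nakai–Moishezon type criterion for supercritical deformed Hermitian–Yang–Mills equation*, J. Differential Geom. 126 (2024).
- [CS] T. Collins, Y. Shi, *Stability and the deformed Hermitian–Yang–Mills equation*, arXiv:2004.04831.
- [CY] T. Collins, S.-T. Yau, *Moment maps, nonlinear PDE, and stability in mirror symmetry*, arXiv:1811.04824.
- [De] J.-P. Demailly, *Champs magnétiques et inégalités de Morse pour la d″-cohomologie*, Ann. Inst. Fourier 35 (1985).
- [EKL] L. Ein, O. Küchle, R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995).
- [Fa] Y.-W. Fan, *Notes on the deformed Hermitian–Yang–Mills equations and the large scaling limits of stability conditions*, arXiv:2604.22246.
- [Fg] B. Fang, *Central charges of T-dual branes for toric varieties*, Trans. Amer. Math. Soc. 373 (2020).
- [FLZ] L. Fu, C. Li, X. Zhao, *Stability manifolds of varieties with finite Albanese morphisms*, Trans. Amer. Math. Soc. 375 (2022).
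- [GRRZ] F. Giovenzana, A.-A. Robotis, F. Rota, V. Zuliani, *Stability conditions supported on Lefschetz classes*, arXiv:2608.16013.
- [Ik] A. Ikeda, *Mass growth of objects and categorical entropy*, Nagoya Math. J. 244 (2021).
- [Ir] H. Iritani, *An integral structure in quantum cohomology and mirror symmetry for toric orbifolds*, Adv. Math. 222 (2009).
- [Jo] D. Joyce, *Conjectures on Bridgeland stability for Fukaya categories of Calabi–Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow*, EMS Surv. Math. Sci. 2 (2015).
- [LYZ] N. C. Leung, S.-T. Yau, E. Zaslow, *From special Lagrangian to Hermitian–Yang–Mills via Fourier–Mukai*, Adv. Theor. Math. Phys. 4 (2000).
- [Li] C. Li, *A remark on stability conditions on smooth projective varieties*, arXiv:2601.22994.
- [L+] C. Li, Zhiyu Liu, Ziqi Liu, E. Macrì, A. Perry, P. Stellari, X. Zhao, *Stability conditions and moduli spaces on projective families*, arXiv:2607.28411.
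- [LMPSZ] C. Li, E. Macrì, A. Perry, P. Stellari, X. Zhao, *Stability conditions on products of curves and Hilbert schemes of surfaces*, arXiv:2512.14207.
- [Liu] Y. Liu, *Stability conditions on product varieties*, arXiv:1907.09326.
- [Mä] A. Mäkelä, *Negative effective divisors and Bridgeland stability of line bundles on surfaces*, arXiv:2608.26080.
- [Po] A. Polishchuk, *Constant families of t-structures on derived categories of coherent sheaves*, Mosc. Math. J. 7 (2007).
- [St1] J. Stoppa, *Nakai–Moishezon criteria and the toric Thomas–Yau conjecture*, arXiv:2505.07228.
- [St2] J. Stoppa, *Special Lagrangian sections and stability conditions on threefolds*, arXiv:2508.17709.
- [TY] R. Thomas, S.-T. Yau, *Special Lagrangians, stable bundles and mean curvature flow*, Comm. Anal. Geom. 10 (2002).
- [Ti] G. Tian, *On a set of polarized Kähler metrics on algebraic manifolds*, J. Differential Geom. 32 (1990).
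- [Xu] C. Xu, *Bridgeland stability and Gieseker stability I: Limit stability*, arXiv:2610.37032.
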